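\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\begin{center}{\Large\bf Spontaneous generation of Gaussian optimizers}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\begin{minipage}{13cm}
{\bf Abstract}: We show that for each state of finitely many bosonic
modes with finite energy there is a pure Gaussian state whose covariance
is no larger, and whose output entropy is no larger for every Gaussian
channel at once. The proof rests on a sum rule for lowering operators.
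It follows that the entanglement of formation of every multimode
Gaussian state is attained by a Gaussian decomposition, and that the
energy-constrained classical capacity of every Gaussian channel is given
by a single-letter Gaussian formula. No symmetry or threshold condition
is needed. The same theorem gives the sharp entropic uncertainty relation
for three or more equally spaced quadratures.
\end{minipage}\end{center}

\subsection*{Introduction}

A pure Gaussian state of $n$ oscillators is singled out by first order
equations: up to a displacement, it is killed by $n$ lowering operators.
Such states are also expected to solve the basic entropy minimization
problems of quantum optics. Two forms of this expectation have been
studied for over twenty years. One says that Gaussian ensembles attain
the classical capacity of every bosonic Gaussian channel \cite{hw,hsurv}.
The other says that Gaussian decompositions attain the entanglement of
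formation of every Gaussian state (\cite{geof}; \cite{kw}, Problem 29).
We prove both.

In \cite{bo}, Branson and {\O}rsted obtained the spectrum of the
conformal Laplacian on the sphere from commutation relations alone. They
compress these relations between two eigenspaces, and find a quadratic
equation linking adjacent eigenvalues. A sum over the lowering operators
$M_i$ then shows that an eigenfunction which is not at the bottom can
always be lowered. Thus a wrong eigenvalue leads to a contradiction.

Here we too sum over lowering operators, and a similar pattern appears in
a nonlinear problem. The eigenvalues
are now those of the output state belonging to an unknown minimizer. We
compress the lowering operators of a Gaussian state between its
eigenvectors. The quadratic equation for adjacent eigenvalues is
(\ref{quadr}), and the sum rule is Proposition \ref{sumrule}. It shows
that any vector not killed by all the lowering operators can be improved.

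The argument works for several channels simultaneously, and this leads
to our main result, Theorem \ref{main}. In its simplest form it says that
for each state $\rho$ there is {\em one} pure Gaussian state $\Omega$ with
$$
\gamma_\Omega\le\gamma_\rho\quad\mbox{and}\quad
S(\Phi\Omega)\le S(\Phi\rho)\ \mbox{ for every Gaussian channel }\Phi,
$$
where $\gamma$ is the covariance matrix and $S$ the von Neumann entropy.
The two conjectures are Corollaries \ref{eof} and \ref{capacity}.
Corollary \ref{uncert} proves an uncertainty relation conjectured by
Kechrimparis and Weigert \cite{kech}.

Important special cases are known. Giovannetti, Holevo and
Garc\'{\i}a-Patr\'on \cite{ghg} found the minimal output entropy of
gauge-covariant and gauge-contravariant channels. This gives the capacity
when a threshold condition on the energy holds; see \cite{hsurv}. Holevo
and Filippov \cite{hf} treated one-mode measurement channels without that
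condition. Giedke et al.\ \cite{sym} found the entanglement of formation
of symmetric two-mode states. General two-mode states are addressed in
\cite{mm} and in a 2026 preprint of Adesso \cite{ad}, which also covers
bisymmetric states. De Palma and Trevisan \cite{dt} proved Gaussian
optimality in inequalities of Brascamp--Lieb type, where output entropies
are balanced against the input entropy by a scaling condition. A proof of
the related entropy photon-number inequality, which also uses the Hessian
at a minimizer, was announced by OpenAI in 2026. The two items from 2026
are quoted from memory, and our account of that year may be incomplete.
Nothing below depends on them.

The idea of summing a second variation over a family of test vectors
supplied by a symmetry is due to Frank and Lieb \cite{fl}. The particular
variation (\ref{curve}) is one step of the familiar diffusion that
describes heterodyne detection \cite{wm}.

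\subsection*{Gaussian states and their lowering operators}

Let $R_1,\dots,R_{2n}$ be the operators $q_1,p_1,\dots,q_n,p_n$ on
$L^2(\mathbb R^n)$, with $[q_j,p_k]=i\delta_{jk}$. Their real linear
combinations are called {\em quadratures}. All states are assumed to have
finite second moments, and unit vectors are identified with pure states.
Inner products are linear in the second argument, and $\av{X}$ denotes
an expectation. The covariance matrix of a state is
$$
\gamma_{ab}=\re\av{R_aR_b}-\av{R_a}\av{R_b}.
$$

Let $\cG$ be the set of centered pure Gaussian states, that is, the
metaplectic orbit of the oscillator ground state. An element $\Omega$ is
determined by $\gamma_\Omega$, and the sets
$\{\Omega\in\cG:\gamma_\Omega\le\gamma\}$ are compact. The {\em lowering
operators} of $\Omega$ are the complex combinations of the $R_a$ that
kill $\Omega$. They commute, and form an $n$-dimensional Hilbert space
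with squared norm $[M,M^*]$. We choose an orthonormal basis
$M_1,\dots,M_n$, and put $N=\sum_jM_j^*M_j$.

Every Gaussian channel $\Phi$ has the following form (\cite{hbook},
Chapter 12). One adjoins finitely many modes in a centered pure Gaussian
state $\Omega_0$. One splits the enlarged space of quadratures into
commuting symplectic subspaces $A$ and $B$, so that the Hilbert space
becomes $\cH_A\otimes\cH_B$. Then
$$
\Phi\rho=\Tr_B(\rho\otimes\Omega_0),
$$
up to a displacement which we may ignore. Displacing $\rho$ does not
change $S(\Phi\rho)$.

We use the following standard facts \cite{hbook,wehrl}. The entropy is
concave and subadditive. It is trace-norm continuous on sets of states
with bounded second moments. Among states of given covariance, the
Gaussian has the largest entropy. In particular, if $a_1,a_2,\dots$ is a
complete system of canonical annihilation operators, then
\begin{equation}\label{maxent}
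S\le\sum_kg(\av{a_k^*a_k}),\qquad g(x):=(x+1)\log(x+1)-x\log x.
\end{equation}

We also need the normal form of a bipartite pure Gaussian state
\cite{hw,br}. Applied to $\Omega\otimes\Omega_0$, it gives complete
canonical systems $a_k$ for $A$ and $b_k$ for $B$, and numbers
$r_1,\dots,r_l>0$, such that
\begin{equation}\label{normal}
c_k=a_k\cosh r_k-b_k^*\sinh r_k,\qquad
d_k=b_k\cosh r_k-a_k^*\sinh r_k\qquad(k\le l),
\end{equation}
together with the $a_k$ and $b_k$ for $k>l$, form an orthonormal basis of
lowering operators for $\Omega\otimes\Omega_0$. With these $a_k$,
equality holds in (\ref{maxent}) for $\Phi\Omega$. Put
$$
y_k:=\log\coth r_k,\qquad L(y):=\frac{y}{\sinh y},\qquad L(0):=1.
$$
The function $L$ is positive, even, and strictly decreasing in $|y|$. We have
\begin{equation}\label{hyp}
\cosh y_k=\coth2r_k,\qquad g'(\sinh^2r_k)\sinh2r_k=2L(y_k).
\end{equation}
Each $c_k$ and $d_k$ is a combination of the $M_j$ and the lowering
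operators of $\Omega_0$. Define a homogeneous quadratic polynomial
$B_\Phi$ on $\mathbb C^n$ by
\begin{equation}\label{defB}
2\sum_{k\le l}L(y_k)c_kd_k=B_\Phi(M_1,\dots,M_n)+\cdots,
\end{equation}
where each omitted term contains a lowering operator of $\Omega_0$.

Now fix Gaussian channels $\Phi_1,\dots,\Phi_p$ on our $n$ modes, weights
$w_\nu\ge0$, and a positive definite real symmetric matrix $h$. We study
\begin{equation}\label{functional}
\cE(\rho):=\sum_\nu w_\nu S(\Phi_\nu\rho)+\av{H}_\rho,\qquad
H:=\sum_{a,b}h_{ab}R_aR_b.
\end{equation}
Given $\Omega\in\cG$, normal ordering gives
\begin{equation}\label{ordered}
H=\av{H}_\Omega+\sum_{j,k}P_{jk}M_j^*M_k+\tfrac12\big(Q(M)+Q(M)^*\big),
\end{equation}
with $P$ Hermitian and $Q$ a homogeneous quadratic polynomial. Positivity
of $h$ means that for some $\kappa>0$,
\begin{equation}\label{esti}
\sum_{j,k}P_{jk}\bar\mu_j\mu_k+\re Q(\mu)\ge\kappa|\mu|^2,
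\qquad\mu\in\mathbb C^n.
\end{equation}
Averaging over $\mu$ and $i\mu$ shows that $P\ge\kappa$. Call $\Omega$
{\em stationary} for $\cE$ if, for some choice of normal forms,
\begin{equation}\label{stat}
Q+\sum_\nu w_\nu B_{\Phi_\nu}=0.
\end{equation}

\begin{lem}\label{start}
$\cE$ attains a minimum on $\cG$, and any $\Omega$ at which it does so is
stationary.
\end{lem}

{\em Proof:} On $\cG$, the function $\cE$ is continuous and at least
$\tr h\gamma_\Omega$. So a minimizer $\Omega$ exists. Let $Z$ be the left
side of (\ref{stat}), evaluated at $M$, and let
$\Omega_s=e^{s(Z^*-Z)}\Omega\in\cG$ for real $s$. In the state
$\Omega_s\otimes\Omega_0$ we have
$\av{c^*c'}=O(s^2)$ for any lowering operators $c,c'$ of
$\Omega\otimes\Omega_0$, and the omitted terms of (\ref{defB}) have
expectation zero.

For $k\le l$, (\ref{normal}) gives $a_k=c_k\cosh r_k+d_k^*\sinh r_k$, so
$$
\av{a_k^*a_k}=\sinh^2r_k+\sinh2r_k\,\re\av{c_kd_k}+O(s^2).
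$$
For $k>l$ we have $g(\av{a_k^*a_k})=g(O(s^2))=o(s)$. By (\ref{maxent})
and (\ref{hyp}),
$$
S(\Phi\Omega_s)\le S(\Phi\Omega)+\re\av{B_\Phi(M)}_{\Omega_s}+o(s)
$$
for each of our channels. Therefore
$$
0\le\cE(\Omega_s)-\cE(\Omega)\le\re\av{Z}_{\Omega_s}+o(s)
=s\|Z^*\Omega\|^2+o(s).
$$
Taking $s<0$ gives $Z^*\Omega=0$, and hence $Z=0.\qquad\square$

\medskip
We shall show that a stationary $\Omega$ minimizes $\cE$ among {\em all}
states.

\subsection*{The sum rule}

Fix $\Omega\in\cG$, one channel $\Phi$, and a unit vector $\psi$ in the
Schwartz space. Write the Schmidt decomposition
$$
\Psi:=\psi\otimes\Omega_0=\sum_is_i\,e_i\otimes f_i,\qquad s_i>0.
$$
The $\lambda_i:=s_i^2$ are the nonzero eigenvalues of $\Phi\psi$. The
$e_i$ and $f_i$ are Schwartz functions, since they are multiples of
partial inner products with $\Psi$. In this section, expectations are
taken in $\Psi$, and $\tilde X:=X-\av{X}$.

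Let $X=X_A+X_B$ be a complex affine function of the quadratures, split
into parts acting on $\cH_A$ and $\cH_B$. Its compressions between
Schmidt vectors are the numbers
$$
x_{ij}:=\av{e_i,X_Ae_j},\qquad x'_{ij}:=\av{f_j,X_Bf_i}.
$$
They describe the action of both $X$ and $X^*$:
\begin{equation}\label{compress}
\av{e_i\otimes f_j,X\Psi}=s_jx_{ij}+s_ix'_{ij},\qquad
\av{X^*\Psi,e_j\otimes f_i}=s_ix_{ij}+s_jx'_{ij}.
\end{equation}
Put
\begin{equation}\label{defT}
\begin{aligned}
T_{ij}(X)&:=\re\,\av{X\Psi,e_i\otimes f_j}\av{X^*\Psi,e_j\otimes f_i}\\
&=s_is_j(|x_{ij}|^2+|x'_{ij}|^2)+(\lambda_i+\lambda_j)\re\bar x_{ij}x'_{ij},
\end{aligned}
\end{equation}
and for $\delta\ge0$,
$$
D_\delta(X):=\sum_{i,j}L_{ij}^\delta T_{ij}(X),\qquad
L_{ij}^\delta:=s_is_j\int_\delta^\infty\frac{dt}{(\lambda_i+t)(\lambda_j+t)}.
$$
Note that
$$
0\le L_{ij}^\delta\le L_{ij}^0=L(y_{ij})\le1,\qquad y_{ij}:=\log(s_i/s_j).
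$$
The series converges absolutely. Indeed,
\begin{equation}\label{absconv}
|T_{ij}(X)|\le(\lambda_i+\lambda_j)(|x_{ij}|^2+|x'_{ij}|^2),
\end{equation}
while Bessel's inequality gives
\begin{equation}\label{bessel}
\sum_{i,j}(\lambda_i+\lambda_j)|x_{ij}|^2\le\|X_A\Psi\|^2+\|X_A^*\Psi\|^2,
\end{equation}
and likewise for $x'$. By (\ref{defT}), $D_\delta$ is a Hermitian form in
$X$. It satisfies $D_\delta(X^*)=D_\delta(X)$, and it vanishes when
$X\Psi=0$.

We wish to estimate $\sum_jD_0(\tilde M_j)$. The lowering operators of
$\Omega_0$ kill $\Psi$, so an orthonormal basis of them may be added to
the sum without changing it. The sum is then the trace of a Hermitian
form on the lowering operators of $\Omega\otimes\Omega_0$. We may
therefore evaluate it in the basis (\ref{normal}). An unpaired $a_k$ or
$b_k$ has $x'=0$ or $x=0$, and so contributes a nonnegative amount.

Consider one pair $c,d$, and drop the index $k$. Let
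$$
\alpha:=\av{e_i,\tilde ae_j},\quad\beta:=\av{f_j,\tilde b^*f_i},\quad
u:=s_is_j\cosh2r,\quad v:=\tfrac12(\lambda_i+\lambda_j)\sinh2r;
$$
these four numbers depend on $i,j$. By (\ref{normal}) and (\ref{defT}),
$$
T_{ij}(\tilde c)+T_{ij}(\tilde d^*)
=u(|\alpha|^2+|\beta|^2)-2v\re\bar\alpha\beta.
$$
On the other hand, $\tilde c$ and $\tilde d$ commute. Expanding
$\tilde c\tilde d+\tilde d\tilde c$ gives
$$
2\re\av{\tilde c\tilde d}=2\cosh2r\,\re\av{\tilde a\tilde b}
-\tfrac12\sinh2r\,\av{\tilde a^*\tilde a+\tilde a\tilde a^*
+\tilde b^*\tilde b+\tilde b\tilde b^*}.
$$
Here $\av{\tilde a\tilde b}=\av{\tilde b^*\Psi,\tilde a\Psi}
=\sum_{i,j}s_is_j\alpha\bar\beta$. So by (\ref{bessel}),
\begin{equation}\label{defU}
2\re\av{\tilde c\tilde d}\le\sum_{i,j}U_{ij},\qquad
U_{ij}:=2u\re\bar\alpha\beta-v(|\alpha|^2+|\beta|^2).
\end{equation}
Both quadratic forms are diagonal in $\alpha\pm\beta$, and we find
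\begin{equation}\label{key}
\begin{aligned}
&L(y_{ij})\big(T_{ij}(\tilde c)+T_{ij}(\tilde d^*)\big)-L(y)U_{ij}\\
&\qquad=\tfrac12\big(L(y_{ij})-L(y)\big)(u-v)\,|\alpha+\beta|^2\\
&\qquad\quad+\tfrac12\big(L(y_{ij})+L(y)\big)(u+v)\,|\alpha-\beta|^2.
\end{aligned}
\end{equation}
The last term is nonnegative. As for the one before it, (\ref{hyp}) gives
$$
u-v=s_is_j\sinh2r\,(\cosh y-\cosh y_{ij}).
$$
This vanishes exactly when
\begin{equation}\label{quadr}
s_i^2-2s_is_j\coth2r+s_j^2=0.
\end{equation}
The roots are $s_i=s_j(\tanh r)^{\pm1}$, which is the relation between
adjacent Schmidt coefficients of the Gaussian state killed by $c$ and
$d$. The factor $L(y_{ij})-L(y)$ vanishes at the same two roots. Both
factors are positive between the roots and negative outside them. Thus
(\ref{key}) is nonnegative, whatever the spectrum of $\Phi\psi$ may be.

Summing over $i,j$ and using (\ref{defU}), we get
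$$
D_0(\tilde c)+D_0(\tilde d)\ge2L(y)\re\av{\tilde c\tilde d}.
$$
Now sum over the pairs. The omitted terms of (\ref{defB}) still kill
$\Psi$ after centering. This proves:

\begin{propo}\label{sumrule}
For every $\Omega\in\cG$, every Gaussian channel $\Phi$, and every unit
Schwartz function $\psi$,
$$
\sum_{j=1}^nD_0(\tilde M_j)\ge\re\av{B_\Phi(\tilde M_1,\dots,\tilde M_n)}.
$$
\end{propo}

The parameter $\delta$ will let us work with a smooth substitute for the
entropy. It is removed by the next lemma.

\begin{lem}\label{uniform}
As $\delta\to0$, $D_\delta(\tilde M_j)\to D_0(\tilde M_j)$ uniformly for
$\psi$ in the unit sphere of any finite-dimensional space of Schwartz
functions.
\end{lem}

{\em Proof:} Let $\chi_i:=(\delta/(\lambda_i+\delta))^{1/2}\le1$. The
Schwarz inequality on $[0,\delta]$ gives
$0\le L^0_{ij}-L^\delta_{ij}\le\chi_i\chi_j$. So by (\ref{absconv}),
$|D_0(X)-D_\delta(X)|$ is at most
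$$
\sum_i\chi_i\lambda_i\big(\|X_Ae_i\|^2+\|X_A^*e_i\|^2
+\|X_Bf_i\|^2+\|X_B^*f_i\|^2\big).
$$
We have $\sum_i\lambda_i\|X_Ae_i\|^4\le\|X_A^*X_A\Psi\|^2$, and similarly
for the other three terms. For the $X$ in question these moments are
bounded on our sphere. By the Schwarz inequality again, the error is at
most a constant times $(\sum_i\lambda_i\chi_i^2)^{1/2}$. Separating the
$\lambda_i$ above and below $\sqrt\delta$, we get for $\delta<1$
$$
\sum_i\lambda_i\chi_i^2\le\sqrt\delta+\frac{2S(\Phi\psi)}{\log(1/\delta)}.
$$
Finally, $S(\Phi\psi)$ is bounded on our sphere by
(\ref{maxent}).$\qquad\square$

\subsection*{The entropy inequality}

For $0<\delta<1$ let
$$
\eta(x):=\delta\log\delta-(x+\delta)\log(x+\delta),\qquad
S_\delta(\sigma):=\Tr\eta(\sigma).
$$
Since $\eta(0)=0$ and $\eta'(x)=-1-\log(x+\delta)$, the number
$S_\delta(\sigma)$ increases to $S(\sigma)$ as $\delta\downarrow0$. The
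function $\eta$ is analytic near $[0,1]$. Hence $S_\delta$ is smooth in
the trace norm, and the resolvent expansion gives
\begin{equation}\label{taylor}
S_\delta(\sigma+\xi)=S_\delta(\sigma)+\Tr\eta'(\sigma)\xi
+\tfrac12\sum_{i,j}\eta_{ij}|\xi_{ij}|^2+O(\|\xi\|_1^3).
\end{equation}
Here the sum is over a full eigenbasis of $\sigma$, including its kernel,
and $\eta_{ij}$ is the divided difference of $\eta'$ at
$\lambda_i,\lambda_j$. Note that $s_is_j\eta_{ij}=-L^\delta_{ij}$.

Let $M$ be one of the $M_j$, and let $\mu=\av{M}_\psi$. For small
$z\in\mathbb C$, let $\psi_z$ be the normalization of
\begin{equation}\label{curve}
\psi+z\tilde M\psi-\tfrac12|z|^2Y\psi,\qquad Y:=M^*M-2\bar\mu M+|\mu|^2.
\end{equation}
The point of this choice is that $M$ and $Y$ preserve the
finite-dimensional spectral subspaces $\{N\le J\}$.

\begin{lem}\label{second} At $z=0$,
$$
\partial_z\partial_{\bar z}\av{H}_{\psi_z}=\re\av{M^*[H,M]}_\psi,\qquad
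\partial_z\partial_{\bar z}S_\delta(\Phi\psi_z)=-D_\delta(\tilde M).
$$
\end{lem}

{\em Proof:} Write $X=\tilde M$. Then $X\psi\perp\psi$, and
$Y=X^*X+iR$, where $R=-i(\mu M^*-\bar\mu M)$ is a quadrature. So the
vector (\ref{curve}) has norm $1+O(|z|^3)$, and the normalization may be
ignored. If $\Pi$ is the projection on $\psi$, the coefficient of
$|z|^2$ in the projection on $\psi_z$ is
$$
X\Pi X^*-\tfrac12(Y\Pi+\Pi Y^*)=M\Pi M^*-\tfrac12(M^*M\Pi+\Pi M^*M).
$$
This gives the first formula.

For the second, let $K$ and $K'$ be the bounded operators obtained by
applying $\eta'$ to the reduced states of $\Psi$ on $\cH_A$ and $\cH_B$.
Then $K\Psi=K'\Psi$. Complete the $e_i$ to an orthonormal basis of
$\cH_A$, with $s_i=0$ for the new indices. Put
$$
t_{ij}:=\av{e_i\otimes f_j,X\Psi}=s_jx_{ij}+s_ix'_{ij},
$$
where the last term is absent if $s_i=0$. The coefficient of $z$ in
$\Phi\psi_z$ has matrix entries $t_{ij}s_j$. So by (\ref{taylor}),
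\begin{equation}\label{midway}
\partial_z\partial_{\bar z}S_\delta(\Phi\psi_z)
=\sum_{i,j}\eta_{ij}\lambda_j|t_{ij}|^2
+\av{X\Psi,KX\Psi}-\re\av{Y\Psi,K\Psi}.
\end{equation}
Now $K$ commutes with the quadratures in $B$, and $K'$ with those in $A$.
Thus
$$
\av{R\Psi,K\Psi}=\av{R_A\Psi,K'\Psi}+\av{R_B\Psi,K\Psi}
$$
is real, and $Y$ may be replaced by $X^*X$ in (\ref{midway}). For the
same reason,
$$
\av{X^*X\Psi,K\Psi}=\av{X\Psi,\,K'X_A\Psi+KX_B\Psi}.
$$
The last two terms of (\ref{midway}) therefore add up to
$$
\re\av{X\Psi,(K-K')X_A\Psi}
=\re\sum_{i,j}\eta_{ij}(\lambda_i-\lambda_j)\bar t_{ij}s_jx_{ij}.
$$
Finally,
$$
\lambda_jt_{ij}+(\lambda_i-\lambda_j)s_jx_{ij}
=s_is_j(s_ix_{ij}+s_jx'_{ij}).
$$
So the terms with $s_i=0$ cancel. By (\ref{compress}) and (\ref{defT}),
the remaining terms give $-D_\delta(X).\qquad\square$

\medskip
We can now carry out the descent to the bottom state.

\begin{theorem}\label{entro}
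Let $\Omega\in\cG$ be stationary for $\cE$, and let $\kappa$ be as in
{\rm(\ref{esti})}. Then for every state $\rho$,
\begin{equation}\label{stable}
\cE(\rho)\ge\cE(\Omega)+\kappa\av{N}_\rho.
\end{equation}
In particular, $\cE$ has exactly one minimizer, and it is pure and
Gaussian.
\end{theorem}

{\em Proof:} Fix $J\ge0$. Let $\cE_\delta$ be $\cE$ with $S_\delta$ in
place of $S$, and let $\psi^\delta$ minimize $\cE_\delta$ on the unit
sphere of $\{N\le J\}$. Take expectations in $\psi^\delta$, and put
$\mu_j=\av{M_j}$. By (\ref{ordered}) and the commutation relations,
$$
\sum_jM_j^*[H,M_j]=-\sum_{j,k}P_{jk}M_j^*M_k-Q(M)^*.
$$
Substituting $M_j=\tilde M_j+\mu_j$, and using (\ref{esti}) and
$P\ge\kappa$, we obtain
$$
\sum_j\re\av{M_j^*[H,M_j]}\le-\kappa\av{N}-\re\av{Q(\tilde M)}.
$$

The variations (\ref{curve}) stay in $\{N\le J\}$, so
$\partial_z\partial_{\bar z}\cE_\delta\ge0$ along each of them. Sum over
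$j$, and apply Lemma \ref{second}, Lemma \ref{uniform}, and Proposition
\ref{sumrule} to each channel. As $\delta\to0$, this gives
$$
0\le-\kappa\av{N}
-\re\Big\langle\Big(Q+\sum_\nu w_\nu B_{\Phi_\nu}\Big)(\tilde M)\Big\rangle+o(1).
$$
The middle term vanishes by (\ref{stat}). Hence $\av{N}\to0$, and
$\psi^\delta\to\Omega$ up to phase.

For any unit $\psi\in\{N\le J\}$ and $\delta<\delta_0$,
$$
\cE(\psi)\ge\cE_\delta(\psi)\ge\cE_\delta(\psi^\delta)
\ge\cE_{\delta_0}(\psi^\delta).
$$
Let $\delta\to0$ and then $\delta_0\to0$, to get
$\cE(\psi)\ge\cE(\Omega)$.

Any unit vector with finite second moments is the limit of its normalized
truncations, in the form norm of $N$. Both $\av{H}$ and the entropies
converge along this sequence. So the inequality holds for all pure
states, and by concavity for all states.

To get (\ref{stable}), replace $H$ by $H-\kappa'N$ with $\kappa'<\kappa$.
Up to an additive constant, this is again a positive definite quadratic
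Hamiltonian. It has the same $Q$, so $\Omega$ is still stationary. Apply
what has just been proved, and let $\kappa'\to\kappa$. The last assertion
of the theorem follows from Lemma \ref{start}.$\qquad\square$

\medskip
Write $V(h,w)$ for the minimum of (\ref{functional}), and $\Omega(h,w)$
for the minimizer. Two consequences are immediate.

First, consider $m$ copies of our system, with the channels
$\Phi_\nu^{\otimes m}$ and the Hamiltonian $H^{(m)}$ which is the sum of
$m$ copies of $H$. Normal forms may be chosen copy by copy. So
$\Omega(h,w)^{\otimes m}$ satisfies (\ref{stat}), and Theorem \ref{entro}
gives
\begin{equation}\label{additive}
\sum_\nu w_\nu S(\Phi_\nu^{\otimes m}\rho)+\av{H^{(m)}}_\rho\ge mV(h,w)
\end{equation}
for every state $\rho$ of the $m$ copies.

Second, $V$ is a minimum of functions linear in $(h,w)$. The minimizer is
unique, and it stays in a compact subset of $\cG$ as $(h,w)$ varies
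locally. It follows that $V$ is differentiable where $h>0$ and all
$w_\nu>0$, with
\begin{equation}\label{gradient}
\nabla_hV=\gamma_\Omega,\qquad
\frac{\partial V}{\partial w_\nu}=S(\Phi_\nu\Omega),\qquad
\Omega=\Omega(h,w).
\end{equation}

These facts let us eliminate $h$ and $w$. By an {\em ensemble} for $\rho$
we mean a representation $\rho=\int\rho_x\,d\pi(x)$, where the $\rho_x$
are states and $\pi$ is a probability measure.

\begin{theorem}\label{main}
Let $\rho=\int\rho_x\,d\pi(x)$ be an ensemble for a state of $m\ge1$
copies of an $n$-mode system, with finite second moments. Let
$\bar\gamma$ be the average of the covariance matrices of the $m$
marginals of $\rho$. Then there is an $n$-mode state $\Omega\in\cG$ such
that $\gamma_\Omega\le\bar\gamma$ and
\begin{equation}\label{dominate}
S(\Phi\Omega)\le\frac1m\int S(\Phi^{\otimes m}\rho_x)\,d\pi(x)
\end{equation}
for every Gaussian channel $\Phi$ on $n$ modes.
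\end{theorem}

{\em Proof:} After a common displacement of the $\rho_x$, we may assume
that $\rho$ is centered. Each $\Phi$ determines, through
(\ref{dominate}), a closed subset of the compact set
$\{\Omega\in\cG:\gamma_\Omega\le\bar\gamma\}$. So it is enough to treat
finitely many channels $\Phi_\nu$. Let $\sigma_\nu$ be the corresponding
right sides of (\ref{dominate}). They are finite by concavity and
(\ref{maxent}).

Apply (\ref{additive}) to each $\rho_x$ and integrate. This shows that
$$
F(h,w):=V(h,w)-\tr h\bar\gamma-\sum_\nu w_\nu\sigma_\nu\le0.
$$
Hence for $\varepsilon>0$, the function
$$
F(h,w)+\varepsilon\Big(\log\det h-\tr h+\sum_\nu(\log w_\nu-w_\nu)\Big)
$$
tends to $-\infty$ at infinity and at the boundary of
$\{h>0,\ w_\nu>0\}$. At an interior maximum, (\ref{gradient}) gives
$$
\gamma_\Omega=\bar\gamma+\varepsilon(I-h^{-1})\le\bar\gamma+\varepsilon I,
\qquad
S(\Phi_\nu\Omega)=\sigma_\nu+\varepsilon(1-w_\nu^{-1})\le\sigma_\nu+\varepsilon.
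$$
Any limit point of these $\Omega$ as $\varepsilon\to0$ has the required
properties.$\qquad\square$

\medskip
{\bf Remark}: Conversely, suppose that $\gamma_\Omega\le\gamma$. A
Gaussian state of covariance $\gamma$ is the average of displacements of
$\Omega$, taken against a classical Gaussian distribution of covariance
$\gamma-\gamma_\Omega$. For this {\em Gaussian ensemble} and its tensor
powers, equality holds in (\ref{dominate}) for every $\Phi$.

\subsection*{Entanglement of formation and classical capacity}

Divide the $n$ modes between two parties. The {\em entanglement of
formation} $E_F(\rho)$ is the infimum of $\int S(\Tr_B\psi_x)\,d\pi(x)$
over all ensembles of pure states $\psi_x$ for $\rho$. Its Gaussian
version, introduced in \cite{geof}, is
$$
E_G(\gamma):=\min\{S(\Tr_B\Omega):\Omega\in\cG,\ \gamma_\Omega\le\gamma\}.
$$
The partial trace is a Gaussian channel. So Theorem \ref{main} and the
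remark after it give:

\begin{cor}\label{eof}
For any numbers of modes on the two sides, any state $\rho$ with finite
second moments, and any $m\ge1$,
$$
E_F(\rho^{\otimes m})\ge mE_G(\gamma_\rho).
$$
If $\rho$ is Gaussian, equality holds and is attained by a Gaussian
ensemble. In particular, $E_F$ and its regularization both equal $E_G$ on
all Gaussian states.
\end{cor}

Next let $\Phi$ be any Gaussian channel, let $H$ be as in
(\ref{functional}), and let $E>\inf\operatorname{spec}H$. Put
$$
C_m:=\sup\Big\{S(\Phi^{\otimes m}\rho)
-\int S(\Phi^{\otimes m}\rho_x)\,d\pi(x)\Big\},
$$
the supremum being over all ensembles with $\av{H^{(m)}}_\rho\le mE$. The
coding theorem for constrained channels (\cite{hbook}, Chapters 11 and
12) says that the classical capacity of $\Phi$ at mean input energy $E$
is $\lim_mC_m/m$. Let $\rho_\gamma$ denote the centered Gaussian state of
covariance $\gamma$.

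\begin{cor}\label{capacity}
For every $m$, $C_m=mC_1$. The classical capacity is
$$
C_1=\max\{S(\Phi\rho_\gamma)-S(\Phi\Omega):
\Omega\in\cG,\ \gamma_\Omega\le\gamma,\ \tr h\gamma\le E\}.
$$
\end{cor}

{\em Proof:} The maximum exists by compactness. Tensor powers of a
Gaussian ensemble show that $C_m/m$ is at least this large.

Conversely, let an admissible ensemble be given. Then
$\tr h\bar\gamma\le E$. Center each marginal of $\rho$ by a displacement,
and let $\bar\rho$ be the average of the resulting states. It has
covariance $\bar\gamma$. By subadditivity, concavity, and the maximality
of Gaussian entropy,
$$
S(\Phi^{\otimes m}\rho)\le mS(\Phi\bar\rho)\le mS(\Phi\rho_{\bar\gamma}).
$$
Theorem \ref{main} bounds the remaining integral from
below.$\qquad\square$

\subsection*{Uncertainty relations for several quadratures}

For a nonzero quadrature $R$, let $\mathsf h_\rho(R)$ be the differential
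entropy of its distribution in the state $\rho$. Such entropies are
limits of output entropies, so Theorem \ref{main} applies to them too.

\begin{cor}\label{uncert}
For each state $\rho$ with finite second moments, there is an
$\Omega\in\cG$ with $\mathsf h_\Omega(R)\le\mathsf h_\rho(R)$ for all
$R\ne0$. In particular, consider one mode, and let weights $w_\nu\ge0$
and angles $\theta_\nu$ satisfy $\sum w_\nu=1$ and
$\sum w_\nu e^{2i\theta_\nu}=0$. Then
\begin{equation}\label{angles}
\sum_\nu w_\nu\,\mathsf h_\rho(q\cos\theta_\nu+p\sin\theta_\nu)
\ge\tfrac12\log(\pi e),
\end{equation}
with equality for the oscillator ground state.
\end{cor}

{\em Proof:} Take $\Omega$ from Theorem \ref{main}, with $m=1$ and the
trivial ensemble. Given $R$, choose a quadrature $R'$ with $[R,R']=i$.
Let $\Phi_t$ be the Gaussian channel that keeps only the mode $(R,R')$
and adds classical noise of variance $t$ to $R'$. A one-mode Gaussian
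state has entropy $g(\sqrt{\det\gamma}-\frac12)$. So as $t\to\infty$,
$$
S(\Phi_t\Omega)=\mathsf h_\Omega(R)+\tfrac12\log\frac{et}{2\pi}+o(1).
$$

Wehrl's inequality \cite{wehrl} says that the entropy of a one-mode state
is at most the differential entropy of its Husimi probability density,
minus $\log2\pi$. Use coherent states whose $R$-variance is
$\varepsilon$. The first marginal of the Husimi density of $\Phi_t\rho$
is the law of $R+\sqrt\varepsilon\,\xi$, with $\xi$ an independent
standard normal variable. The second marginal has variance $t+O(1)$. By
subadditivity,
$$
S(\Phi_t\rho)\le\mathsf h_\rho(R+\sqrt\varepsilon\,\xi)
+\tfrac12\log\frac{et}{2\pi}+o(1).
$$
Thus $\mathsf h_\Omega(R)\le\mathsf h_\rho(R+\sqrt\varepsilon\,\xi)$.
Differential entropy is upper semicontinuous under weak convergence with
convergence of second moments, so we may let $\varepsilon\to0$.

For one mode, the variance of $q\cos\theta+p\sin\theta$ in $\Omega$ has
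the form
$$
\tfrac12\big(\cosh2r+\sinh2r\cos2(\theta-\theta_0)\big)
\ge\tfrac12e^{2r\cos2(\theta-\theta_0)},
$$
the inequality being convexity of the exponential. Taking logarithms and
averaging with the $w_\nu$ gives (\ref{angles}).$\qquad\square$

\medskip
For two perpendicular directions, (\ref{angles}) is the inequality of
Beckner \cite{bec} and of Bia{\l}ynicki-Birula and Mycielski \cite{bbm}.
For equal weights and $\theta_\nu=2\pi\nu/k$ with $k\ge3$, it is the
relation conjectured in \cite{kech}.

\medskip
{\bf Remark}: The sum rule is used with nonnegative weights, so the
method as given does not allow the input entropy to be subtracted from
$\cE$. We therefore make no claim about minimal output entropy at
prescribed positive input entropy, or about quantum capacities.

\begin{thebibliography}{99}\small
\bibitem{ad} G. Adesso, Optimality of Gaussian entanglement of formation,
preprint (2026).
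\bibitem{bec} W. Beckner, Inequalities in Fourier analysis,
Ann. of Math. 102 (1975), 159--182.
\bibitem{bbm} I. Bia{\l}ynicki-Birula and J. Mycielski, Uncertainty
relations for information entropy in wave mechanics,
Comm. Math. Phys. 44 (1975), 129--132.
\bibitem{br} A. Botero and B. Reznik, Modewise entanglement of Gaussian
states, Phys. Rev. A 67 (2003), 052311.
\bibitem{bo} T. Branson and B. {\O}rsted, Spontaneous generation of
eigenvalues, J. Geom. Phys. 56 (2006), 2261--2278.
\bibitem{dt} G. De Palma and D. Trevisan, The generalized strong
subadditivity of the von Neumann entropy for bosonic quantum systems,
J. Math. Phys. 65 (2024).
\bibitem{fl} R. Frank and E. Lieb, Sharp constants in several
inequalities on the Heisenberg group, Ann. of Math. 176 (2012), 349--381.
\bibitem{sym} G. Giedke, M. Wolf, O. Kr\"uger, R. Werner, and J. Cirac,
Entanglement of formation for symmetric Gaussian states,
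Phys. Rev. Lett. 91 (2003), 107901.
\bibitem{ghg} V. Giovannetti, A. Holevo, and R. Garc\'{\i}a-Patr\'on,
A solution of Gaussian optimizer conjecture for quantum channels,
Comm. Math. Phys. 334 (2015), 1553--1571.
\bibitem{hsurv} A. Holevo, Gaussian optimizers and the additivity problem
in quantum information theory, Russian Math. Surveys 70 (2015), 331--367.
\bibitem{hbook} A. Holevo, {\em Quantum Systems, Channels, Information},
2nd ed., De Gruyter, 2019.
\bibitem{hf} A. Holevo and S. Filippov, Quantum Gaussian maximizers and
log-Sobolev inequalities, Lett. Math. Phys. 113 (2023).
\bibitem{hw} A. Holevo and R. Werner, Evaluating capacities of bosonic
Gaussian channels, Phys. Rev. A 63 (2001), 032312.
\bibitem{kech} S. Kechrimparis and S. Weigert, Geometry of uncertainty
relations for linear combinations of position and momentum,
J. Phys. A 51 (2018), 025303.
\bibitem{kw} O. Kr\"uger and R. Werner, Some open problems in quantum
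information theory, arXiv:quant-ph/0504166.
\bibitem{mm} P. Marian and T. Marian, Entanglement of formation for an
arbitrary two-mode Gaussian state, Phys. Rev. Lett. 101 (2008), 220403.
\bibitem{wehrl} A. Wehrl, General properties of entropy,
Rev. Mod. Phys. 50 (1978), 221--260.
\bibitem{wm} H. Wiseman and G. Milburn, {\em Quantum Measurement and
Control}, Cambridge University Press, 2010.
\bibitem{geof} M. Wolf, G. Giedke, O. Kr\"uger, R. Werner, and J. Cirac,
Gaussian entanglement of formation, Phys. Rev. A 69 (2004), 052320.
\end{thebibliography}

\end{document}
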